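\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Ham}{\mathcal H}
\newcommand{\A}{\mathcal A}
\newcommand{\Ev}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\begin{center}
{\bf\LARGE Thermal ripples of two-dimensional\\[1mm] crystalline membranes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study an elastic sheet fluctuating in three-dimensional space at positive
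temperature and zero tension. For the lattice F\"oppl--von K\'arm\'an model we
prove that height differences at distance $\ell$ are at least of order
$\sqrt\ell$, and that this is not their true order. Measured in $L^p$, $p>2$,
they are larger by a power of $\log\ell$ on all but a vanishing proportion of
dyadic scales. This holds for all temperatures and elastic constants, and it
excludes the square-root law of Nelson and Peliti. We also obtain a square-root
lower bound for free flakes of particles with pair interactions, including
self-avoiding ones. The proofs use bending deformations that depend on the
configuration.
\end{abstract}

\section{Introduction}

A crystalline membrane is a two-dimensional solid that can move in a third
dimension. Suspended graphene is the best known example \cite{FLK}. The basic
question about such a sheet is how rough it is at positive temperature. One
expects height differences at distance $\ell$ to be of order $\ell^\zeta$, with
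a universal exponent $\zeta=1-\eta/2$. The harmonic approximation gives
$\zeta=1$, but it neglects the stretching that accompanies bending, and this
effect dominates at large distances. D.~R.~Nelson and L.~Peliti \cite{NP} took
it into account self-consistently and found $\zeta=1/2$, assuming that the
elastic constants stay positive at long wavelengths. J.~A.~Aronovitz and
T.~C.~Lubensky \cite{AL} argued by an expansion around dimension four that this
assumption fails, so that the sheet should be rougher than $\sqrt\ell$. The
screening approximation of P.~Le~Doussal and L.~Radzihovsky gives
$\zeta\approx0.59$ (see the review \cite{LR}), and simulations give similar
values \cite{B,L}. None of these computations is rigorous. Ripples at zero
temperature have been analysed mathematically by M.~Friedrich and U.~Stefanelli
\cite{FS}. At positive temperature the usual arguments of Mermin--Wagner type
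\cite{M,P,FP,MP} give logarithmic lower bounds, and we know of no earlier proof
of a polynomial one.

We will prove that $\sqrt\ell$ is a lower bound, and that it is exceeded by an
unbounded factor. We do not obtain the strict inequality $\zeta>1/2$, since our
gain is a power of $\log\ell$. Nor do we prove an upper bound, so the existence
of the flat phase remains open.

The lower bound comes from bending the sheet in such a way that each small piece
is moved almost rigidly. The strain that remains is proportional to the height
of the sheet, so a sheet that is too flat can be bent cheaply. For the
improvement we attach a stretching modulus to every square. It decreases on
average with the size of the square, so it can change appreciably on only a few
scales. If the roughness is of order $\sqrt\ell$, we show that it does change:
either it is small, and then bending is too cheap, or it is not, and then
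flattening the ripples lowers it further.

Several ingredients are borrowed. The tilt symmetry of the model is well known
in physics \cite{GDLP}. Integration by parts along a slowly varying symmetry is
the classical Bogoliubov inequality, as used by N.~D.~Mermin \cite{M}, and the
comparison of two opposite deformations is due to C.-E.~Pfister \cite{P}.
Deformations adapted to the configuration were used by D.~Ioffe, S.~Shlosman and
Y.~Velenik \cite{ISV} and by T.~Richthammer \cite{R1,R2}. Exploiting scales on
which a monotone quantity hardly changes is a device from homogenisation
\cite{AS,D}. Stiffnesses of finite regions also appear in recent work on planar
$O(N)$ models \cite{ON}.

Section 2 contains the results and section 3 the objects needed for the lattice
model. In section 4 we derive Theorem \ref{main} from six lemmas, which are
proved in section 5. Particle systems are treated in section 6.

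\section{The Results}

Let $\mathbb T_N=(\Z/N\Z)^2$ and $\A=\{e_1,e_2,e_1+e_2\}$. These are the bond
directions of the triangular lattice in oblique coordinates. A configuration
consists of heights $h:\mathbb T_N\to\R$, in-plane displacements
$u:\mathbb T_N\to\R^2$ and a macroscopic strain $m\in\R^\A=\R^3$. The strain
$\eps(x)\in\R^3$ and the curvature $\Delta h(x)$ at a site $x$ are
\begin{align*}
\eps_a(x)&=m_a+a\cdot\big(u(x+a)-u(x)\big)+\tfrac12\big(h(x+a)-h(x)\big)^2,\\
\Delta h(x)&=\sum_{a\in\A}\big(h(x+a)+h(x-a)-2h(x)\big).
\end{align*}
Given a positive definite symmetric $3\times3$ matrix $K$ and $\kappa>0$, the
F\"oppl--von K\'arm\'an energy is
\begin{equation}\label{ham}
\Ham=\frac12\sum_{x\in\mathbb T_N}
\Big[\eps(x)\cdot K\eps(x)+\kappa\,(\Delta h(x))^2\Big].
\end{equation}
This is a lattice version of the model of \cite{NP,AL}, with the temperature
absorbed in $K$ and $\kappa$. We consider the probability measure with density
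proportional to $e^{-\Ham}$, where $h$ and $u$ are taken modulo constants. Since
$m$ is integrated over, the sheet is under no tension. Its roughness at scale
$\ell$ is
\[
R_p(\ell):=\max_{\|x\|_\infty\le\ell}\big(\E|h(x)-h(0)|^p\big)^{2/p}.
\]
The law of Nelson and Peliti says that $R_p(\ell)$ is of order $\ell$.

\begin{theorem}\label{main}
Let $K$ and $\kappa$ be arbitrary and let $p>2$. There are $c_0>0$ and
$C<\infty$, independent of $N$, with the following properties.
\begin{enumerate}
\item[(a)] $R_2(\ell)\ge c_0\ell$ for all integers $1\le\ell\le N/4$.
\item[(b)] For every $A\ge2$, at most $CA^{22p/(p-2)}$ of the scales
$\ell\in\{1,2,4,8,\dots\}$ with $\ell\le N/4$ satisfy $R_p(\ell)\le A\ell$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $p>2$ and $0<\gamma<(p-2)/(22p)$. Uniformly in $N\ge2^{J+2}$, all but $o(J)$
of the scales $\ell=2,4,\dots,2^J$ satisfy
$R_p(\ell)\ge\ell(\log\ell)^\gamma$. Moreover
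\[
\lim_{\ell\to\infty}\;\limsup_{N\to\infty}\;\frac{R_p(\ell)}{\ell}=\infty.
\]
\end{corollary}

The energy \eqref{ham} is an approximation for small slopes, and it ignores
self-avoidance. Neither simplification is responsible for the square-root bound.
Consider $n\ge4$ particles $r_1,\dots,r_n\in\R^3$ with energy
\[
U=\sum_{i<j}V_{ij}(d_{ij}),\qquad d_{ij}=|r_i-r_j|,\qquad V_{ij}\in C^2(0,\infty).
\]
We assume that $e^{-U}$ is integrable modulo translations, and let $\mu$ be the
corresponding Gibbs measure. Write $r_i=(x_i,y_i,z_i)$ in the positively oriented
orthonormal frame in which
\begin{equation}\label{frame}
r_1=0,\qquad r_2=(0,y_2,0),\qquad r_3=(x_3,y_3,0),\qquad y_2,x_3>0.
\end{equation}
One should think of a square flake, with $r_1,r_2$ the ends of one side, $r_3$ on
the opposite side and $r_4$ at the centre. The event that the flake has width of
order $L$ and thickness at most $2H$ is
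\[
\mathrm{Flat}(L,H):=\big\{L\le x_4\le x_3-L,\ \text{ and }
|x_i|\le10L,\ |z_i|\le H\text{ for all }i\big\}.
\]
We measure the total strength of the interactions by
\[
\Xi_H:=n+\sum_{i<j}\Big(1+\frac{d_{ij}^2}{H^2}\Big)
\sup_{d_{ij}/2\le d\le2d_{ij}}\big(d|V_{ij}'(d)|+d^2|V_{ij}''(d)|\big).
\]

\begin{theorem}\label{flake}
There is a universal constant $C$ such that for all $L,H,\lambda>0$
\[
\mu\big(\mathrm{Flat}(L,H)\cap\{\Xi_H\le\lambda\}\big)
\le C\Big(\frac{H^2\sqrt\lambda}{L^2}+\frac HL\Big).
\]
\end{theorem}

For the usual networks of springs and repulsive beads one can take $\lambda$ of
order $n$, as we check in section 6. A flat flake, for which $n$ is of order
$L^2$, is then unlikely to have thickness much smaller than $\sqrt L$.

\section{The Setting}

Up to section 5, the letters $c,C$ denote positive constants depending only on
$K,\kappa,p$. For matrices, $|\cdot|$ is the Hilbert--Schmidt norm and $Y^+$ is
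the positive part of $Y$.

\subsection{The Gibbs measure}

The linear map $(m,u)\mapsto(m_a+a\cdot(u(x+a)-u(x)))_{a,x}$ is injective modulo
constants. Indeed, if the image vanishes, then summing over $x$ gives $m=0$. The
directions $e_1,e_2$ show that $u_1$ depends only on $x_2$ and $u_2$ only on
$x_1$. The third direction shows that their increments are constant, hence zero
by periodicity.

Thus, given $h$, the pair $(m,u)$ is Gaussian, with a fixed covariance and a mean
that is quadratic in $h$. The marginal density of $h$ is at most a constant times
$\exp(-\frac\kappa2\sum(\Delta h)^2)$. So the measure is well defined and has all
moments. It is translation invariant, and the triangle inequality gives
\begin{equation}\label{subadd}
R_p(M\ell)\le M^2R_p(\ell)\qquad(M=1,2,\dots).
\end{equation}
The stress at $x$ is $\sigma(x):=K\eps(x)$. As
$\nabla_m\Ham=\sum_x\sigma(x)$ has mean zero, translation invariance implies
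\begin{equation}\label{zero}
\E\,\sigma(x)=0.
\end{equation}

\subsection{Deformations}

Let $B$ be a divergence-free affine vector field on the configuration space. We
call $s:=B\Ham$ its \emph{score}. Integration by parts gives
\begin{equation}\label{ibp}
\E[Bf]=\E[fs]
\end{equation}
if $f$ is continuously differentiable along $B$ and $f,Bf$ are square integrable.
No regularity is needed in variables that $B$ does not move. We use two kinds of
fields.

A \emph{displacement} is given by $v:\mathbb T_N\to\R^2$. It moves $u$ with
velocity $v$ and fixes $h$ and $m$. Its score is
\[
s^v=\sum_x\sigma(x)\cdot\eps^v(x),\qquad
\eps^v_a(x):=a\cdot(v(x+a)-v(x)).
\]

A \emph{bending} $B=B_{w,z}$ is given by a smooth function $w$ on $(\R/N\Z)^2$
and a site $z$. It is defined by
\[
Bh(x)=w(x),\qquad Bu(x)=-\big(h(x)-h(z)\big)\nabla w(x),\qquad Bm=0.
\]
Its linear part is nilpotent, so it is divergence-free. Put $G(x):=B\eps(x)$,
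$\partial_a:=a\cdot\nabla$ and $h_a(x,t):=(1-t)h(x)+th(x+a)$. The coefficient of
$h(x)-h(z)$ in $G_a(x)$ is $\partial_aw(x)-w(x+a)+w(x)$, and that of
$h(x+a)-h(z)$ is $w(x+a)-w(x)-\partial_aw(x+a)$. By Taylor's formula,
\begin{equation}\label{G}
G_a(x)=-\int_0^1\partial_a^2w(x+ta)\,\big(h_a(x,t)-h(z)\big)\,dt.
\end{equation}
Only second derivatives of $w$ appear, which reflects the tilt symmetry. The
score of $B$ is
\[
s=\sum_xs(x),\qquad s(x):=\sigma(x)\cdot G(x)+\kappa\,\Delta h(x)\Delta w(x).
\]

\begin{lemma}\label{cost}
(a) The score of $B_{w,z}$ satisfies
\begin{equation}\label{fisher}
\E s^2=\sum_x\E[G(x)\cdot KG(x)]+\kappa\sum_x(\Delta w(x))^2.
\end{equation}
If $k\le N/4$, $w$ is supported in $z+(-2k,2k)^2$, and its second derivatives are
bounded by $b$, then $\E s^2\le Cb^2k^2(1+R_2(k))$.

(b) If $\psi$ is a polynomial in the height differences, then
\[
\E[\psi\,(s^v)^2]=\E[\psi]\sum_x\eps^v(x)\cdot K\eps^v(x).
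\]
\end{lemma}

\subsection{The modulus of a square}

For $k\le N/4$, a \emph{$k$-square} is a set $Q=z_Q+\{0,\dots,k-1\}^2$. Its
interior is $Q^\circ:=z_Q+\{1,\dots,k-2\}^2$. The variables at sites of $Q^\circ$
occur only in those terms of \eqref{ham} that are indexed by $x\in Q$.

Let $\F_Q$ be generated by $m$ and by the differences of $h$ and $u$ between
sites outside $Q^\circ$. We write $\E_Q,\Var_Q,\Cov_Q$ for conditioning on
$\F_Q$, and define
\[
S_Q:=\sum_{x\in Q}\sigma(x),\qquad D_Q:=k^{-2}\Cov_Q(S_Q),\qquad Y_Q:=K-D_Q.
\]
The random matrix $Y_Q$ is the stretching modulus of $Q$ with its boundary
clamped. It need not be positive, but $Y_Q\le K$, so $|Y_Q^+|\le|K|$.

\begin{lemma}\label{apriori}
If $\psi\ge0$ is a polynomial in the height differences outside $Q^\circ$, then
$\E[\psi\Tr D_Q]\le C\,\E\psi$.
\end{lemma}

In particular the quantity
\[
\Phi(k):=\E\big[\Tr D_Q-\Tr(I+D_Q)^{-1}\big],
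\]
which depends on $Q$ only through $k$, satisfies
\begin{equation}\label{bounded}
-3\le\Phi(k)\le C.
\end{equation}

\section{Proof of Theorem \ref{main}}

\subsection{The square-root bound}

Fix a smooth $W_0$ supported in $(-1,1)^2$ with $W_0(0)=1$. Take $w=W_0(\cdot/\ell)$,
$B=B_{w,0}$ and $f=h(0)-h(\ell e_1)$. Then $Bf=1$. By \eqref{ibp}, the
Cauchy--Schwarz inequality and Lemma \ref{cost},
\[
1\le\E f^2\,\E s^2\le C\ell^{-2}R_2(\ell)\big(1+R_2(\ell)\big).
\]
This proves part (a). From now on we write $R:=R_p\ge R_2$. Since $R\ge c_0$, we
may replace $1+R_2(k)$ by $R(k)$ in Lemma \ref{cost}.

\subsection{Two scales}

Fix a smooth $W$ supported in $(\frac14,\frac34)^2$ with $W(\frac12,\frac12)=1$,
and put $\Gamma:=(-\partial_a^2W)_{a\in\A}$. The three polynomials
$(a\cdot\xi)^2$ are linearly independent. Taking Fourier transforms, so are the
three components of $\Gamma$. By convergence of Riemann sums there is therefore
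an $M_0\ge8$ such that
\begin{equation}\label{gram}
M^{-2}\sum_{j\in\{0,\dots,M-1\}^2}\big(\nu\cdot\Gamma(j/M)\big)^2\ge c
\qquad\text{for all }M\ge M_0,\ |\nu|=1.
\end{equation}

Let $k<\ell\le N/4$ be powers of two with $M:=\ell/k\ge M_0$. We set
\[
\rho:=\frac{R(\ell)}{\ell}\ge c_0,\qquad
\delta:=\Phi(\ell)-\Phi(k)+\frac{R(k)}{R(\ell)},\qquad \theta:=1-\frac2p.
\]
Our aim is to bound $\delta$ from below in terms of $\rho$.

Divide $\Lambda:=\{0,\dots,\ell-1\}^2$ into $M^2$ $k$-squares $Q$, and write
$\av{\cdot}$ for the average over these squares. Let $\G$ be generated by $m$ and
the differences outside $\bigcup Q^\circ$, so that
$\F_\Lambda\subset\G\subset\F_Q$. Given $\G$, the configurations in the interiors
$Q^\circ$ are independent, and each has the same conditional law as given $\F_Q$.
Put
\begin{gather*}
h_Q:=h(z_Q)-h(0),\qquad \tilde S:=\E[S_\Lambda\mid\G],\qquad
V:=\ell^{-2}\Cov_\Lambda(\tilde S),\\
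\bar D:=\E_\Lambda\av{D_Q},\qquad \bar Y:=K-\bar D.
\end{gather*}
For $T\ge1$ let $\Ev:=\{\Tr\bar D\le T\}\in\F_\Lambda$. By Lemma \ref{apriori},
$\Prob(\Ev^c)\le C/T$. If $\delta$ is small, the moduli of the small squares are
nearly equal:

\begin{lemma}\label{mono}
We have $0\le\E\Tr V\le\Phi(\ell)-\Phi(k)$, and
\begin{equation}\label{const}
\E\big[1_\Ev\av{|Y_Q-\bar Y|}\big]\le CT\sqrt\delta,\qquad
\E\big[1_\Ev\av{|h_Q|\,|Y_Q-\bar Y|}\big]\le CT\sqrt{R(\ell)\delta}.
\end{equation}
\end{lemma}

In particular $R(k)\le\delta R(\ell)$.

\subsection{Bending the large square}

For the rest of the proof, $w:=W(\cdot/\ell)$ and $B:=B_{w,0}$, with strain rate
$G$ and score $s$. This field moves only variables in $\Lambda^\circ$. Hence
$s=\sum_Qs_Q$ with $s_Q:=\sum_{x\in Q}s(x)$, and Lemma \ref{cost} gives
\begin{equation}\label{s2}
\E s^2\le CR(\ell)\ell^{-2}.
\end{equation}
On a small square, $B$ acts almost like the uniform strain $h_Qg_Q$, where
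\[
g_Q:=\ell^{-2}\,\Gamma(z_Q/\ell)\in\R^3.
\]

\begin{lemma}\label{approx}
Write $s_Q=h_Q\,g_Q\cdot S_Q+r_Q$. For every $Q$ and every $x\in Q$,
\[
\E|G(x)-h_Qg_Q|^2\le C\ell^{-4}R(k),\qquad
\E\Var_Q(r_Q)\le Ck^2\ell^{-4}R(k).
\]
\end{lemma}

The next two lemmas bound the mean modulus $y:=\E\av{|Y_Q^+|}$ from opposite
sides. The first says that a soft sheet is rough. The second says that ripples
lower the modulus unless it is already small.

\begin{lemma}\label{soft}
$1\le C\rho^2\big(y^\theta+\sqrt\delta\big)$.
\end{lemma}

\begin{lemma}\label{flatten}
$y\le C(\rho^2\delta)^{1/10}$.
\end{lemma}

\subsection{Counting the scales}

By Lemmas \ref{soft} and \ref{flatten}, one of the terms
$\rho^2(\rho^2\delta)^{\theta/10}$ and $\rho^2\sqrt\delta$ is at least $c$. As
$\rho\ge c_0$, there is $c_1>0$ such that
\begin{equation}\label{key}
\Phi(\ell)-\Phi(k)+\frac{R(k)}{R(\ell)}\ge c_1\rho^{-q},
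\qquad q:=2+\frac{20}\theta.
\end{equation}

Call a power of two $\ell\le N/4$ \emph{smooth} if $R(\ell)\le A\ell$. Let $j$ be
the least integer with $2^j\ge M_0$ and $A/(c_02^j)\le c_1A^{-q}/2$. Then
$j\le C\log A$. List the smooth scales in increasing order and retain every
$j$-th one. Two consecutive retained scales $k<\ell$ satisfy $\ell/k\ge2^j$, so
part (a) gives
\[
\frac{R(k)}{R(\ell)}\le\frac{Ak}{c_0\ell}\le\frac{c_1}2A^{-q}.
\]
By \eqref{key}, $\Phi(\ell)-\Phi(k)\ge c_1A^{-q}/2$. Summing and using
\eqref{bounded}, we see that at most $CA^q$ scales are retained. So there are at
most $CA^q\log A$ smooth scales. Since $q<22/\theta$, this proves part (b).
\hfill$\square$

\medskip
The first assertion of Corollary \ref{cor} is part (b) with $A=J^\gamma$. For the
second, fix $A$. Any finite set of dyadic scales with
$\limsup_NR(\ell)<A\ell$ consists of smooth scales for all large $N$. So there
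are only finitely many such scales. The monotonicity of $R$ extends the
conclusion to all $\ell$.

\section{Proofs of the lemmas}

We fix a smooth $\chi$ that is supported in $(-2,2)^2$ and equals $1$ on
$[-1,1]^2$. For a $k$-square $Q$ we put $\chi_Q(x):=\chi((x-z_Q)/k)$.

\subsection{Cost of a deformation: Lemma \ref{cost}}

Applying \eqref{ibp} to $f=s$ gives
\[
\E s^2=\E[Bs]=\sum_x\E\big[G(x)\cdot KG(x)+\kappa(\Delta w(x))^2
+\sigma(x)\cdot BG(x)\big].
\]
By \eqref{G}, $G(x)$ is a linear function of $h$, so $BG(x)$ is deterministic.
The last term therefore vanishes by \eqref{zero}, and we get \eqref{fisher}.

Under the support assumption only $Ck^2$ sites contribute. At each of them
$|\Delta w|\le Cb$, and $\E|G|^2\le Cb^2R_2(k)$ by \eqref{G} and \eqref{subadd}.

For (b), apply \eqref{ibp} to the displacement and $f=\psi s^v$. The derivative
of $\psi$ is zero, and that of $s^v$ is the constant
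$\sum_x\eps^v(x)\cdot K\eps^v(x)$.

\subsection{Stress fluctuations: Lemma \ref{apriori}}

Let $e\in\R^3$ be a unit vector, and let $E$ be the symmetric $2\times2$ matrix
with $a\cdot Ea=e_a$ for $a\in\A$. Take $v(x)=\chi_Q(x)E(x-z_Q)$. Then $\eps^v=e$
on $Q$. Also, $\eps^v$ is bounded by $C$ and vanishes outside a set of $Ck^2$
sites. The terms of $s^v$ with $x\notin Q$ are $\F_Q$-measurable. Hence, by Lemma
\ref{cost}(b),
\[
\E[\psi\Var_Q(e\cdot S_Q)]=\E[\psi\Var_Q(s^v)]\le\E[\psi\,(s^v)^2]\le Ck^2\,\E\psi.
\]
Now sum over an orthonormal basis.

\subsection{Monotonicity in the scale: Lemma \ref{mono}}

Conditional independence and the law of total covariance give
$D_\Lambda=\bar D+V$. Put $Z_Q:=I+D_Q$, $\bar Z:=I+\bar D$ and
\[
\beta_Q:=\big|Z_Q^{-1/2}(Z_Q-\bar Z)\bar Z^{-1}\big|.
\]
Multiplying out,
\[
\beta_Q^2=\Tr\big[Z_Q^{-1}-\bar Z^{-1}+\bar Z^{-1}(Z_Q-\bar Z)\bar Z^{-1}\big].
\]
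The last term vanishes under $\E_\Lambda\av\cdot$. Since $V\ge0$, we also have
$\Tr(I+D_\Lambda)^{-1}\le\Tr\bar Z^{-1}$. Therefore
\[
\Phi(\ell)-\Phi(k)\ge\E\Tr V+\E\av{\Tr Z_Q^{-1}}-\E\Tr\bar Z^{-1}
=\E\Tr V+\E\av{\beta_Q^2}.
\]
This proves the first assertion and shows that $\E\av{\beta_Q^2}\le\delta$.

On $\Ev$ we have $|\bar Z|\le4T$, and so
\[
|Y_Q-\bar Y|=|Z_Q-\bar Z|\le4T(\Tr Z_Q)^{1/2}\beta_Q.
\]
Lemma \ref{apriori} gives $\E\Tr Z_Q\le C$ and $\E[h_Q^2\Tr Z_Q]\le CR(\ell)$.
Both bounds in \eqref{const} now follow from the Cauchy--Schwarz inequality.

\subsection{Approximation by a uniform strain: Lemma \ref{approx}}

By \eqref{G}, for $x\in Q$ we have $G(x)-h_Qg_Q=G'(x)+h_QG''(x)$, where
\begin{align*}
G'_a(x)&:=-\int_0^1\partial_a^2w(x+ta)\big(h_a(x,t)-h(z_Q)\big)\,dt,\\
G''_a(x)&:=-\int_0^1\big(\partial_a^2w(x+ta)-\partial_a^2w(z_Q)\big)\,dt.
\end{align*}
Here $\E|G'(x)|^2\le C\ell^{-4}R(k)$ and $|G''(x)|\le Ck\ell^{-3}$. By
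\eqref{subadd},
\begin{equation}\label{compare}
k^2\ell^{-2}R(\ell)\le R(k),
\end{equation}
and the first assertion follows.

For the second, we realise both error terms by deformations supported near $Q$.
Let $\mathcal T$ denote the first order Taylor polynomial at $z_Q$, and put
\[
w':=\chi_Q\,(w-\mathcal Tw),\qquad v:=-\chi_Q\,\big(\nabla w-\mathcal T(\nabla w)\big).
\]
The second derivatives of $w'$ are bounded by $C\ell^{-2}$, and
$|\eps^v|\le Ck\ell^{-3}$. On $Q$, the strain rate of $B_{w',z_Q}$ is $G'$, and we
have $\Delta w'=\Delta w$ and $\eps^v=G''$.

Let $s'$ be the score of $B_{w',z_Q}$. Then $r_Q$ is the sum of those terms of
$s'+h_Qs^v$ that are indexed by $x\in Q$. The other terms are $\F_Q$-measurable.
By Lemma \ref{cost} and \eqref{compare},
\begin{align*}
\E\Var_Q(r_Q)&\le2\,\E(s')^2+2\,\E[h_Q^2(s^v)^2]\\
&\le Ck^2\ell^{-4}R(k)+Ck^4\ell^{-6}R(\ell)\le Ck^2\ell^{-4}R(k).
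\end{align*}

\subsection{A soft sheet is rough: Lemma \ref{soft}}

The site $x_0=(\ell/2,\ell/2)$ is one of the corners $z_Q$. So
$f:=h(x_0)-h(0)$ is $\G$-measurable, and $Bf=1$. With $\tilde s:=\E[s\mid\G]$,
formula \eqref{ibp} gives $1=\E[f\tilde s]$. Hence
\begin{equation}\label{cr}
1\le R(\ell)\,\E\tilde s^2,\qquad
\E\tilde s^2=\E s^2-\sum_Q\E\Var_Q(s_Q),
\end{equation}
where the identity uses conditional independence.

By \eqref{fisher}, Lemma \ref{approx} and $c_0\le R(k)\le R(\ell)$,
\[
\E s^2\le\sum_Qk^2\,\E[h_Q^2\,g_Q\cdot Kg_Q]+C\ell^{-2}\sqrt{R(\ell)R(k)}.
\]
On the other hand,
\[
\Var_Q(s_Q)\ge k^2h_Q^2\,g_Q\cdot D_Qg_Q-2\,|\Cov_Q(h_Qg_Q\cdot S_Q,\,r_Q)|.
\]
By Cauchy--Schwarz, Lemma \ref{apriori} with $\psi=h_Q^2$, and Lemma
\ref{approx}, the last term has expectation at most
$Ck^2\ell^{-4}\sqrt{R(\ell)R(k)}$. Summing over the $\ell^2/k^2$ squares and
subtracting, we find
\[
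\E\tilde s^2\le C\ell^{-2}\Big(\E\av{h_Q^2|Y_Q^+|}+R(\ell)\sqrt\delta\Big).
\]
H\"older's inequality and $|Y_Q^+|\le|K|$ give
\[
\E\av{h_Q^2|Y_Q^+|}\le R(\ell)\big(\E\av{|Y_Q^+|^{1/\theta}}\big)^\theta
\le CR(\ell)\,y^\theta.
\]
This is the only place where $p>2$ is needed. Inserting these bounds in
\eqref{cr} proves the lemma.

\subsection{Flattening the ripples: Lemma \ref{flatten}}

Fix $T\ge1$ and a unit vector $e\in\R^3$. Let $\nu:=\bar Ye/|\bar Ye|$, with
$\nu:=e$ if $\bar Ye=0$. This vector is $\F_\Lambda$-measurable, so it is constant
along every field that moves only variables in $\Lambda^\circ$. Define
\[
X:=\sum_Qk^2h_Q\,\nu\cdot g_Q=\av{h_Q\,\nu\cdot\Gamma(z_Q/\ell)},
\qquad t:=\frac{\ell}{T^2\sqrt{R(\ell)}}.
\]
The $\G$-measurable variable $X$ is the amplitude of one ripple of size $\ell$.

\emph{Step 1: the ripple is rarely small.} For $a\in\A$, let $B^a$ be the bending
given by the function $\Gamma_a(\cdot/\ell)$ and the site $0$, and let $s^a$ be its
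score. It moves only variables in $\Lambda^\circ$, and $s^a$ obeys the bound
\eqref{s2}. By \eqref{gram},
\[
\sum_a\nu_aB^aX=\av{(\nu\cdot\Gamma(z_Q/\ell))^2}\ge c.
\]
Apply \eqref{ibp} to $B^a$ and $f=\nu_a\tanh(X/t)$, and sum over $a$. This gives
\[
\frac ct\,\E\tanh'(X/t)\le\sum_a\E|s^a|\le C\frac{\sqrt{R(\ell)}}\ell,
\]
and therefore
\begin{equation}\label{anti}
\Prob(|X|\le t)\le CT^{-2}.
\end{equation}

\emph{Step 2: bending along the ripple changes the stress.} Put
\[
\varphi:=1_\Ev\tanh(X/t),\qquad F:=e\cdot(S_\Lambda-\E_\Lambda S_\Lambda),
\qquad \tilde F:=\E[F\mid\G].
\]
The derivative $BX=\av{W(z_Q/\ell)\,\nu\cdot\Gamma(z_Q/\ell)}$ is bounded and
$\F_\Lambda$-measurable. So $\varphi$ and $B\varphi$ are $\G$-measurable, with
$|\varphi|\le1$ and $|B\varphi|\le C/t$. Also
$BF=\sum_{x\in\Lambda}e\cdot KG(x)$. Formula \eqref{ibp} with $f=\varphi F$ reads
\[
\E[\varphi\,BF]=\E[F(\varphi s-B\varphi)].
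\]
Write $F=\tilde F+(F-\tilde F)$ on the right. By conditional independence, the
second part contributes $\E[\varphi\sum_Q\Cov_Q(e\cdot S_Q,s_Q)]$. Thus
\begin{equation}\label{identity}
\E\Big[\varphi\sum_Q\Big(\sum_{x\in Q}e\cdot KG(x)-\Cov_Q(e\cdot S_Q,s_Q)\Big)\Big]
=\E[\tilde F(\varphi s-B\varphi)].
\end{equation}

By Lemma \ref{mono}, $\E\tilde F^2=\ell^2\,\E[e\cdot Ve]\le\ell^2\delta$. Together
with \eqref{s2}, this bounds the right hand side of \eqref{identity} by
\[
C\ell\sqrt\delta\,\Big(\frac{\sqrt{R(\ell)}}\ell+\frac1t\Big)
\le CT^2\sqrt{R(\ell)\delta}.
\]
On the left hand side, the term belonging to $Q$ equals
\[
k^2h_Q\,e\cdot Y_Qg_Q+\sum_{x\in Q}e\cdot K\big(G(x)-h_Qg_Q\big)
-\Cov_Q(e\cdot S_Q,r_Q).
\]
By Lemmas \ref{apriori} and \ref{approx}, the last two expressions have $L^1$ norm
at most $Ck^2\ell^{-2}\sqrt{R(k)}$. Their total contribution is therefore at most
$C\sqrt{R(\ell)\delta}$.

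As $\varphi$ vanishes off $\Ev$, the second bound in \eqref{const} lets us replace
$Y_Q$ by $\bar Y$ at a cost of $CT\sqrt{R(\ell)\delta}$. Finally,
$\sum_Qk^2h_Q\,e\cdot\bar Yg_Q=|\bar Ye|\,X$. We arrive at
\begin{equation}\label{gain}
\E\big[1_\Ev\,|\bar Ye|\,X\tanh(X/t)\big]\le CT^2\sqrt{R(\ell)\delta}.
\end{equation}

\emph{Step 3: conclusion.} The function $X\tanh(X/t)$ is nonnegative, and it is at
least $ct$ when $|X|>t$. On the event $\Ev\cap\{|X|\le t\}$ we use
$|\bar Ye|\le CT$ and \eqref{anti}. Dividing \eqref{gain} by $t$, we obtain
\[
\E[1_\Ev|\bar Ye|]\le C\big(T^{-1}+\rho T^4\sqrt\delta\big).
\]
Summing over an orthonormal basis gives the same bound for $\E[1_\Ev|\bar Y|]$.
By \eqref{const} and $\rho\ge c_0$,
\[
y\le|K|\,\Prob(\Ev^c)+\E[1_\Ev|\bar Y|]+\E[1_\Ev\av{|Y_Q-\bar Y|}]
\le C\big(T^{-1}+\rho T^4\sqrt\delta\big).
\]
If $\rho^2\delta\le1$, choose $T=(\rho^2\delta)^{-1/10}$. Otherwise the lemma
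follows from $y\le|K|$.

\section{Proof of Theorem \ref{flake}}

In this section $c,C$ are universal constants, and $c_*>0$ is a sufficiently small
one. We may assume that $\lambda\ge n$, since otherwise the event is empty, and
that $H\le c_*L$, since otherwise the bound is trivial. Let
\[
\Omega:=\mathrm{Flat}(L,H)\cap\{\Xi_H\le\lambda\},\qquad
t_0:=c_*\min\big\{(H\sqrt\lambda)^{-1},L^{-1}\big\}.
\]
In the coordinates \eqref{frame}, $\mu$ is proportional to
$y_2^2\,x_3\,e^{-U}\,dy_2\,dx_3\,dy_3\,dr_4\cdots dr_n$.

For $|t|\le t_0$ we wrap the flake around a cylinder of curvature $t$, using
\[
(x,y,z)\mapsto\big((t^{-1}-z)\sin tx,\ y,\ t^{-1}-(t^{-1}-z)\cos tx\big).
\]
For $t=0$ this is understood to be the identity. The map fixes $r_1$ and $r_2$.
We then rotate about the $y$-axis, through the angle $tx_3/2$, to restore
\eqref{frame}. The new value of $x_3$ is $x_3'=2t^{-1}\sin(tx_3/2)$. Call the
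resulting map of configurations $\Theta_t$. It is injective on $\Omega$, because
$|tx_i|\le10c_*$ and $|tz_i|\le c_*$.

\emph{The cost of $\Theta_t$.} Including the factor $x_3$ in the density, the
Jacobian of $\Theta_t$ is
\[
J_t=\frac{\sin tx_3}{tx_3}\prod_{i\ge4}(1-tz_i).
\]
As $nt^2H^2\le c_*^2$, we have $J_tJ_{-t}\ge c$ on $\Omega$. With $\xi:=x_i-x_j$,
the new distance $d(t)$ of particles $i$ and $j$ satisfies
\[
d(t)^2=(y_i-y_j)^2+(z_i-z_j)^2+\xi^2\omega(t),\qquad
\omega(t):=(1-tz_i)(1-tz_j)\Big(\frac{\sin(t\xi/2)}{t\xi/2}\Big)^2.
\]
For $|t|\le t_0$ we have $|\omega-1|\le\frac12$, $|\omega'|\le C(H+|\xi|)$ and
$|\omega''|\le C(H^2+\xi^2)$. Since $|\xi|\le d_{ij}$, it follows that
\[
d_{ij}/2\le d(t)\le2d_{ij},\qquad
|(\log d)'|^2+|(\log d)''|\le C(H^2+d_{ij}^2).
\]
By the chain rule, $|\partial_t^2(U\circ\Theta_t)|\le CH^2\Xi_H$. Hence on $\Omega$
\[
U\circ\Theta_t+U\circ\Theta_{-t}-2U\le Ct_0^2H^2\lambda\le C.
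\]
A change of variables and the arithmetic-geometric mean inequality now give
\begin{equation}\label{pm}
\mu(\Theta_t\Omega)+\mu(\Theta_{-t}\Omega)\ge c\,\mu(\Omega).
\end{equation}

\emph{The curvature can be read off from the image.} Take a configuration in
$\Theta_t\Omega$. Let $(x',z')$ be the first and third coordinates of its fourth
particle, and let $z_4$ be the height of this particle before the deformation. In
the $(x,z)$-plane the axis of the cylinder is at
$\big(x_3'/2,\ t^{-1}(1-t^2x_3'^2/4)^{1/2}\big)$, and $(x',z')$ is at distance
$|t^{-1}-z_4|$ from it. Squaring, this says that $f(t)=-z_4+tz_4^2/2$, where
\[
f(\tau):=\frac\tau2\big(x'(x'-x_3')+z'^2\big)-z'\big(1-\tau^2x_3'^2/4\big)^{1/2}.
\]
So $|f(t)|\le2H$, and the function $f$ depends only on the image configuration.

The map $\Theta_t$ moves each particle by at most $Cc_*L$. Therefore
$x'(x_3'-x')\ge L^2/2$ and $|z'|\le Cc_*L$, which gives $f'\le-L^2/8$ on
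$[-t_0,t_0]$. Consequently $\Theta_t\Omega$ and $\Theta_{t'}\Omega$ are disjoint
whenever $|t-t'|>32H/L^2$.

Put $t_1:=33H/L^2$. The sets $\Theta_{jt_1}\Omega$ with $|j|\le t_0/t_1$ are
disjoint, so \eqref{pm} implies $(1+c\lfloor t_0/t_1\rfloor)\,\mu(\Omega)\le1$.
Thus
\[
\mu(\Omega)\le C\frac{t_1}{t_0}\le C\frac H{L^2}\big(H\sqrt\lambda+L\big).
\eqno\square
\]

\medskip
It remains to check the example mentioned in section 2. Take a connected piece of
the triangular lattice with $n$ sites. Give each bond the energy $k_0(d-1)^2$ with
$k_0>0$. Let all pairs repel through a $C^2$ function $\phi$ that is positive on
$(0,1)$, vanishes on $[1,\infty)$, and is a multiple of $d^{-12}$ near $0$.
Constants may now depend on $k_0$ and $\phi$.

Integrate with $r_1$ fixed. A spanning tree gives $\int e^{-U/2}\le C^n$, and
small perturbations of the lattice give $\int e^{-U}\ge c^n$. Hence
$\mu(U>C_1n)\le e^{-n}$ for some $C_1$.

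Dividing space into cubes of diameter $1/2$ shows that at most $C(n+U)$ pairs are
within distance $2$. So $\Xi_H\le C(n+U)$ if $H\ge1$ and no bond is longer than
$H$. Theorem \ref{flake} then yields, for $H\ge1$,
\[
\mu\big(\mathrm{Flat}(L,H),\ \text{no bond is longer than }H\big)
\le C\Big(\frac{H^2\sqrt n}{L^2}+\frac HL\Big)+e^{-n}.
\]
For $L$ of order $\sqrt n$ and $H=o(\sqrt L)$ this tends to zero.

\begin{thebibliography}{99}\small

\bibitem{AS} S.~N.~Armstrong, C.~K.~Smart, Quantitative stochastic homogenization
of convex integral functionals, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 423--481.

\bibitem{AL} J.~A.~Aronovitz, T.~C.~Lubensky, Fluctuations of solid membranes,
Phys. Rev. Lett. 60 (1988), 2634--2637.

\bibitem{B} M.~J.~Bowick, S.~M.~Catterall, M.~Falcioni, G.~Thorleifsson,
K.~N.~Anagnostopoulos, The flat phase of crystalline membranes,
arXiv:cond-mat/9603157.

\bibitem{D} P.~Dario, Quantitative homogenization of the disordered $\nabla\phi$
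model, Electron. J. Probab. 24 (2019).

\bibitem{FLK} A.~Fasolino, J.~H.~Los, M.~I.~Katsnelson, Intrinsic ripples in
graphene, Nature Materials 6 (2007), 858--861.

\bibitem{FS} M.~Friedrich, U.~Stefanelli, Ripples in graphene: a variational
approach, Commun. Math. Phys. 379 (2020), 915--954.

\bibitem{FP} J.~Fr\"ohlich, C.-E.~Pfister, On the absence of spontaneous symmetry
breaking and of crystalline ordering in two-dimensional systems, Commun. Math.
Phys. 81 (1981), 277--298.

\bibitem{GDLP} E.~Guitter, F.~David, S.~Leibler, L.~Peliti, Thermodynamical
behavior of polymerized membranes, J. Physique 50 (1989), 1787--1819.

\bibitem{ISV} D.~Ioffe, S.~Shlosman, Y.~Velenik, 2D models of statistical physics
with continuous symmetry: the case of singular interactions, Commun. Math. Phys.
226 (2002), 433--454.

\bibitem{LR} P.~Le~Doussal, L.~Radzihovsky, Anomalous elasticity, fluctuations and
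disorder in elastic membranes, Ann. Phys. 392 (2018), 340--410.

\bibitem{L} J.~H.~Los, M.~I.~Katsnelson, O.~V.~Yazyev, K.~V.~Zakharchenko,
A.~Fasolino, Scaling properties of flexible membranes from atomistic simulations:
application to graphene, arXiv:0903.3847.

\bibitem{M} N.~D.~Mermin, Crystalline order in two dimensions, Phys. Rev. 176
(1968), 250--254.

\bibitem{MP} P.~Mi\l o\'s, R.~Peled, Delocalization of two-dimensional random
surfaces with hard-core constraints, Commun. Math. Phys. 340 (2015), 1--46.

\bibitem{NP} D.~R.~Nelson, L.~Peliti, Fluctuations in membranes with crystalline
and hexatic order, J. Physique 48 (1987), 1085--1092.

\bibitem{P} C.-E.~Pfister, On the symmetry of the Gibbs states in two dimensional
lattice systems, Commun. Math. Phys. 79 (1981), 181--188.

\bibitem{R1} T.~Richthammer, Two-dimensional Gibbsian point processes with
continuous spin symmetries, Stochastic Process. Appl. 115 (2005), 827--848.

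\bibitem{R2} T.~Richthammer, Translation-invariance of two-dimensional Gibbsian
point processes, Commun. Math. Phys. 274 (2007), 81--122.

\bibitem{ON} A short proof of exponential decay in two-dimensional $O(N)$ models,
preprint, arXiv:2612.44513.

\end{thebibliography}

\end{document}
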